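\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\pfb}{\bar{\mathfrak{p}}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\psib}{\bar{\psi}}
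\newcommand{\eps}{\varepsilon}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}

\title[Bad reduction of CM curves]{Bad reduction of CM curves via critical Hecke characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An abelian variety with complex multiplication has potentially good reduction everywhere. It is an open problem to decide which curves with CM Jacobian share this property. We settle this problem for hyperelliptic curves whose Jacobian is isogenous to a power of a CM elliptic curve: there is no such curve in any genus $g\geq 2$. In the first part we attach an Iwasawa module to a map from a curve to a CM elliptic curve and bound its unramified quotient. In the second part we show, using Selmer groups of critical Hecke characters, that this bound forces either bad reduction or a Ceresa cycle of infinite order.
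\end{abstract}

\maketitle

\section{Introduction}
A smooth projective curve $C$ of genus $g\geq 2$ over $\Qbar$ is called a \emph{CM curve} if its Jacobian $J$ has complex multiplication. By a classical theorem of Serre and Tate \cite{ST}, $J$ has potentially good reduction at every finite place. The curve itself may nevertheless degenerate, namely to a singular stable curve of compact type. In genus two these degenerations produce the denominators of the Igusa invariants, which have no counterpart for the $j$-invariants of CM elliptic curves. Some CM curves never degenerate; the curve $y^2+y=x^5$ and the Klein quartic are well-known examples \cite{BMM,Elk}. The problem is to decide which CM curves have potentially good reduction everywhere.

Upper bounds for the bad primes are fairly well understood. For genus two curves with simple Jacobian they are due to Goren and Lauter \cite{GL}. For genus two curves whose Jacobian is the square of an elliptic curve with CM by a maximal order, Lorenzo Garc\'ia, Ritzenthaler and Rodriguez Villegas have given a bound and an algorithm which lists the bad primes \cite{LRV}. It is a different matter to show that there is a bad prime at all. Habegger and Pazuki \cite{HP} have proven that only finitely many genus two curves have potentially good reduction everywhere and CM by the maximal order of a cyclic quartic field with a given real subfield. Their proof rests on Faltings heights and equidistribution, and it does not determine the exceptions. The related theorems of Bilu--Habegger--K\"uhne \cite{BHK} and Li \cite{Li}, that singular moduli and their differences are never units, also rely on archimedean estimates.

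In this paper we treat the curves whose Jacobian is isogenous to a product of elliptic curves with CM by one and the same field. Equivalently, $J$ has the largest possible Picard number $g^2$. For hyperelliptic curves, and thus for all such curves of genus two, we obtain a complete answer:

\begin{thm*}
Let $C$ be a hyperelliptic curve of genus $g\geq 2$ over $\Qbar$ whose Jacobian is isogenous to $E^g$ for an elliptic curve $E$ with complex multiplication by $K$. Then the stable reduction of $C$ is singular at some place whose residue characteristic does not split in $K$.
\end{thm*}

This is Corollary \ref{cor_hyp}. There is no restriction on the genus, the field $K$, the endomorphism ring or the polarization. One case follows from earlier results: $J$ is isomorphic to a product of elliptic curves \cite{Lan}, so its reduction at a non-split prime is superspecial, and Ekedahl's bound for superspecial hyperelliptic curves \cite{Eke} gives the theorem if some prime $\ell\leq 2g$ does not split in $K$. To our knowledge the general statement is new already in genus two.

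Hyperellipticity enters through the field of definition of $C$ and through the vanishing of the Ceresa cycle $[C]-[-1]_*[C]$ on $J$. What we actually prove is the following alternative, cf.\ Theorem \ref{thm_main}:

\begin{thm*}
Let $C$ be a curve of genus $g\geq 2$ over $\Kab$ whose Jacobian is geometrically isogenous to $E^g$, with $E$ as above, and has all its torsion points rational over $\Kab$. If $C$ has potentially good reduction at all places whose residue characteristic does not split in $K$, then its Ceresa cycle has infinite order modulo algebraic equivalence.
\end{thm*}

Let us describe the argument. We choose a map $C\to E$ and an auxiliary prime $p=\pf\pfb$ which splits in $K$. Pulling back the $\pf$-power division tower of $E$ gives a $\Zp$-tower of curves over $C$, and the Tate modules of their Jacobians form an Iwasawa module $M$. Above $\pfb$ the tower has ordinary reduction, so each place above $\pfb$ determines an unramified quotient of $M$ of positive rank. In the first part of the paper we show that no quotient of positive rank is unramified at all these places simultaneously. The reason is that the tower becomes inseparable above $\pf$.

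In the second part we expand $M$ around the trivial character. The dependence of the unramified quotient on the place is measured by Galois cohomology classes with coefficients in the characters $\psi^n\psib^{-1}$, $n\geq 2$, where $\psi$ and $\psib$ describe the Galois action on $T_\pf E$ and $T_{\pfb}E$. All these characters are critical. For $n=2$ the corresponding $L$-value is central, and the class comes from the Ceresa cycle. For $n\geq 3$ the $L$-value is not central, and the Selmer group vanishes by the work of Rubin and Kato. The only remaining possibility is that the class for $n=3$ is ramified at a supersingular prime, and this forces bad reduction of $C$.

Several of the ingredients go back to earlier work. Modules like $M$ were introduced by Ihara for the tower of Fermat curves \cite{Iha}. The idea of applying the Iwasawa theory of CM fields to the graded pieces of a fundamental group is due to Kim and Coates--Kim \cite{Kim,CK}, who used it to bound Selmer varieties. We also use the determinant argument of Faltings \cite{Fal}, an argument of Raynaud on $p$-covers of curves \cite{Ray}, and Bloch's method for detecting cycles modulo algebraic equivalence \cite{Blo}.

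The problem for general CM curves is not solved here. In particular, our method says nothing about simple Jacobians. For non-hyperelliptic curves we do not know how to remove the rationality hypothesis over $\Kab$, which is needed only for the vanishing of the Selmer groups.

\part{The division tower of a curve}
Curves over a field are smooth, projective and geometrically connected, unless they occur as special fibers. We fix an imaginary quadratic field $K\subseteq\Qbar$ with maximal abelian extension $\Kab$. A finite place of $\Qbar$ is called \emph{non-split} if its residue characteristic is inert or ramified in $K$. For a number field $L$ and a finite place $v$ of $\Qbar$, let us write $I_v\subseteq G_v\subseteq G_L$ for the inertia and the decomposition group. The $p$-adic cyclotomic character is denoted by $\eps$ and has Hodge--Tate weight $1$. Galois representations and Galois cohomology are continuous.

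\section{Models over the maximal abelian extension}\label{sec_models}
In this section we choose the field of definition and the auxiliary prime.

\begin{defin}
A curve $C$ over $\Qbar$ of genus $g\geq 2$ is \emph{of type $K$} if its Jacobian is isogenous to a power of an elliptic curve with complex multiplication by $K$. It is \emph{admissible} if, in addition, it has a model over $\Kab$ such that all torsion points of the Jacobian are rational over $\Kab$.
\end{defin}

Let $E$ be an elliptic curve over $\Kab$ with complex multiplication by $\Ocal_K$, normalized so that $\Ocal_K$ acts on the Lie algebra through the inclusion $K\subseteq \Kab$. By the main theorem of complex multiplication, $\Gal(\Qbar/\Kab)$ acts on the torsion of $E$ through a character with values in $\Ocal_K^\times$. After twisting by its inverse, we may and will assume that all torsion points of $E$ are rational over $\Kab$. Let us observe that if two abelian varieties over $\Kab$ have rational torsion, then every geometric homomorphism between them is defined over $\Kab$, since the torsion points are Zariski dense.

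\begin{lem}\label{lem_admissible}
Every hyperelliptic curve of type $K$ is admissible.
\end{lem}
\begin{proof}
The Jacobian is isomorphic over $\Qbar$ to $A:=E^g/\Sigma$ for some finite subgroup $\Sigma$. The abelian variety $A$ is defined over $\Kab$ and has rational torsion. The same holds for $A^\vee$, because $\Kab$ contains all roots of unity. Hence the principal polarization $A\to A^\vee$ is defined over $\Kab$. We now use Torelli's theorem in the form given by Serre \cite{Ser}: if a principally polarized abelian variety over a field $k$ of characteristic zero is geometrically the Jacobian of a hyperelliptic curve, then it is the Jacobian of a model of this curve over $k$.
\end{proof}

From now on let $C$ be an admissible curve of type $K$, with Jacobian $J$. By the above observation there is a finite abelian extension $L/K$ over which $C$, $E$, the action of $\Ocal_K$ and an isogeny $J\to E^g$ are defined, and such that
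\begin{equation}\label{eq_abelian}
 L(E_{\mathrm{tors}})\subseteq \Kab .
\end{equation}
Let $f\colon J\to E$ be a component of this isogeny, let $\kappa$ be the canonical class of $C$, and define
\[
 \varphi\colon C\to E,\qquad x\mapsto f\big((2g-2)[x]-\kappa\big).
\]
This map is defined over $L$. It is not constant, since differences of points of $C$ generate $J$. If $C$ is hyperelliptic with involution $\iota$, then $\varphi\circ\iota=-\varphi$.

We fix an odd prime $p$ with the following properties:
\begin{enumerate}
\item $p=\pi\bar\pi$ in $\Ocal_K$, where $\pf:=(\pi)$ and $\pfb:=(\bar\pi)$ are distinct primes,
\item $p$ does not divide $\deg\varphi$,
\item $C$ and $E$ have good reduction at all places of $L$ above $p$.
\end{enumerate}
Every sufficiently large prime which splits completely in the Hilbert class field of $K$ will do. Let $\psi,\psib\colon G_L\to\Zp^\times$ be the characters of $T_\pf E$ and $T_{\pfb}E$. Then $\psi\psib=\eps$ and
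\begin{equation}\label{eq_VJ}
 V_pJ\cong \psi^{\oplus g}\oplus\psib^{\oplus g}.
\end{equation}
Both $E$ and $J$ have ordinary reduction above $p$. On inertia groups we have
\begin{equation}\label{eq_inertia}
 (\psi,\psib)|_{I_v}=(\eps,1)\ \text{ for } v\mid\pf,\qquad (\psi,\psib)|_{I_v}=(1,\eps)\ \text{ for } v\mid\pfb .
\end{equation}
In particular, the characters $\psi^a\psib^b$ are pairwise distinct on every open subgroup of $G_L$.

\section{The module of the division tower}
\subsection{Definition of the module}
For $n\geq 0$ let us define
\[
 C_n:=\{(x,y)\in C\times E:\ \varphi(x)=\pi^n y\},
\]
with transition maps $(x,y)\mapsto(x,\pi y)$. Since $p\nmid\deg\varphi$, the map $\varphi_*\colon T_pJ\to T_pE$ is surjective. Thus $C_n$ is a curve over $L$, and $C_n\to C$ is geometrically an \'etale Galois cover with group $E[\pf^n]$. Its genus is $p^n(g-1)+1$. Let $J_n$ be the Jacobian of $C_n$, and let $B$ be the Prym variety of the first layer, i.e.\ the identity component of the kernel of $J_1\to J$.

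\begin{defin}
The \emph{module of the division tower} is $M:=\varprojlim_n T_pJ_n$, where the limit is taken with respect to push-forward.
\end{defin}

It is a compact module over $\Lambda:=\Zp[[\Gamma]]$, where $\Gamma:=T_\pf E\cong\Zp$ is the covering group. We write $\Gamma$ multiplicatively, fix a generator $\gamma$, and put
\[
 T:=\gamma-1,\qquad \omega_n:=\gamma^{p^n}-1,\qquad \Phi:=1+\gamma+\dots+\gamma^{p-1}.
\]
The action of $G_L$ on $M$ is semi-linear:
\begin{equation}\label{eq_semilinear}
 \sigma(\gamma m)=\gamma^{\psi(\sigma)}\sigma(m).
\end{equation}
In particular, the submodules $T^nM$, $\omega_nM$ and $\Phi M$ are stable under $G_L$.

\begin{lem}\label{lem_control}
The projection induces an injection $M/\omega_nM\hookrightarrow T_pJ_n$. Its cokernel is isomorphic to $\Zp$, with trivial action of $\Gamma$. The $\Lambda$-module $M$ is finitely generated, and there is an isomorphism of $G_L$-modules
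\[
 (M/\Phi M)\otimes\Qp\cong V_pB .
\]
\end{lem}
\begin{proof}
Let $\Pi$ be the geometric pro-$p$ fundamental group of $C$, let $\Pi_n\subseteq\Pi$ be that of $C_n$, and let $H:=\bigcap_n\Pi_n$ be the kernel of $\Pi\to\Gamma$. Then $T_pJ_n=\Pi_n^{\mathrm{ab}}$ and $M=H^{\mathrm{ab}}$. Since $\Pi_n/H\cong\Zp$ has no second homology, the five-term exact sequence reads
\[
 0\to M/\omega_nM\to \Pi_n^{\mathrm{ab}}\to\Pi_n/H\to 0 .
\]
This proves the first claim, and the case $n=0$ gives finite generation by Nakayama's lemma. For $n=1$ we deduce that $\Phi$ has the same kernel on $(M/\omega_1M)\otimes\Qp$ and on $V_pJ_1$. The first kernel is isomorphic to $(M/\Phi M)\otimes\Qp$, because $\omega_1=T\Phi$ and the two factors are coprime in $\Lambda[1/p]$. The second kernel is $V_pB$, because $\Phi$ acts on $V_pJ_1$ as push-forward to $V_pJ$ followed by pull-back.
\end{proof}

\subsection{Local properties}
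The tower behaves quite differently above the two primes $\pf$ and $\pfb$.

\begin{prop}\label{prop_local}
Let $v$ be a finite place of $\Qbar$.
\begin{enumerate}
\item\label{loc_a} If $v\mid\pfb$, then $I_v$ acts $\Lambda$-linearly on $M$ and
\begin{equation}\label{eq_ordinary}
 (\sigma-\eps(\sigma))(\tau-1)M=0\qquad\text{for all }\sigma,\tau\in I_v .
\end{equation}
The module of coinvariants $M_{I_v}$ has $\Lambda$-rank at least $g-1$.
\item\label{loc_b} If $v\nmid p$ and $C$ has potentially good reduction at $v$, then an open subgroup of $I_v$ acts trivially on $M$. If $C$ and $E$ have good reduction at $v$ already over $L$, then $I_v$ acts trivially.
\item\label{loc_c} If $v\mid\pf$, then $B$ has potentially good reduction at $v$, and the reduction has $p$-rank zero.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $v\nmid\pf$, and that $C$ and $E$ have smooth proper models $\Ccal$ and $\Ecal$ over the ring of integers of a finite extension $F$ of $L_v$. By the N\'eron mapping property, $\varphi$ extends to a map $\Ccal\to\Ecal$. Since $\pi$ is a unit at $v$, multiplication by $\pi^n$ is finite \'etale on $\Ecal$. Its pull-back to $\Ccal$ is a smooth proper model of $C_n$. Thus all the curves $C_n$ have good reduction over the same field $F$. As $E$ has potentially good reduction everywhere, this proves \ref{loc_b}.

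For \ref{loc_a} we can take $F=L_v$. The linearity follows from \eqref{eq_inertia} and \eqref{eq_semilinear}. The reduction of $C_n$ is a connected \'etale cyclic cover of degree $p^n$ of an ordinary curve of genus $g$. By the Deuring--Shafarevich formula its $p$-rank is $p^n(g-1)+1$, so it is again ordinary. Hence $T_pJ_n$ has a submodule on which $I_v$ acts by $\eps$, with unramified quotient of rank $p^n(g-1)+1$. Passing to the limit gives \eqref{eq_ordinary}. By Lemma \ref{lem_control}, the image of $M$ in the unramified quotient has rank at least $p^n(g-1)$, and this image is a quotient of $M_{I_v}/\omega_nM_{I_v}$. If $M_{I_v}$ has $\Lambda$-rank $\rho$, then the latter module has $\Zp$-rank $\rho p^n+O(1)$. Therefore $\rho\geq g-1$.

The proof of \ref{loc_c} is given in Appendix \ref{app}.
\end{proof}

\subsection{The unramified quotient}
Let us define
\[
 N:=M\Big/\sum_{v\mid\pfb}\ \sum_{\tau\in I_v}(\tau-1)M ,
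\]
where $v$ runs over all places of $\Qbar$ above $\pfb$. The sum is a $\Lambda$-submodule by Proposition \ref{prop_local}\ref{loc_a}. It is stable under $G_L$, since $G_L$ permutes these places. Thus $N$ is the largest quotient of $M$ which is unramified above $\pfb$.

\begin{thm}\label{thm_torsion}
The $\Lambda$-module $N$ is a torsion module.
\end{thm}
\begin{proof}
Suppose not. Then $Y:=(N/\Phi N)\otimes\Qp$ has dimension $r\geq 1$. It is unramified above $\pfb$, and by Lemma \ref{lem_control} it is a quotient of $V_pB$. For a place $v\mid p$ of $L$, the Hodge--Tate weights of $Y$ at $v$ lie in $\{0,1\}$. Let $h_v$ be the multiplicity of the weight $1$. By Tate's theorem \cite{Tat}, the character $\delta:=\det Y$ agrees with $\eps^{h_v}$ on an open subgroup of $I_v$.

Following Faltings, we first show that
\begin{equation}\label{eq_faltings}
 h:=\sum_{v\mid p}[L_v:\Qp]\,h_v=\frac{r}{2}\,[L:\QQ].
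\end{equation}
Choose an integer $m>1$ which is congruent to $1$ modulo a high power of $p$ and of every rational prime below a bad place of $B$. The reciprocity law for the principal id\`ele $m$ gives
\[
 \prod_{w\mid m}\delta(\Frob_w)^{\ord_w(m)}=m^{h},
\]
where $\Frob_w$ is the arithmetic Frobenius. Each $\delta(\Frob_w)$ is a product of $r$ Frobenius eigenvalues of $B$, so it has complex absolute value $(\mathrm{N}w)^{r/2}$. Taking absolute values proves \eqref{eq_faltings}.

For $v\mid\pfb$ we have $h_v=0$. Let $v\mid\pf$. By Proposition \ref{prop_local}\ref{loc_c}, $V_pB$ becomes crystalline over a finite extension of $L_v$, and all its Newton slopes lie strictly between $0$ and $1$. Here the slopes are normalized so that $\eps$ has slope $1$. The quotient $Y$ is crystalline over the same extension, and by weak admissibility $h_v$ is the sum of its $r$ slopes. Thus $h_v<r$, and
\[
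 h<r\sum_{v\mid\pf}[L_v:\Qp]=\frac{r}{2}\,[L:\QQ].
\]
This contradicts \eqref{eq_faltings}.
\end{proof}

\part{Bad reduction via Selmer groups}
\section{The expansion at the trivial character}
For $n\geq 1$ let us consider the finite-dimensional $G_L$-representation
\[
 W_n:=(M/T^nM)\otimes\Qp .
\]
The operator $t:=\log\gamma$ is well defined on $W_n$ and differs from $T$ by a unit of $\Qp[T]/(T^n)$. By \eqref{eq_semilinear} it satisfies $\sigma t=\psi(\sigma)t\sigma$. In particular, for $n\geq 2$ it induces a surjection of $G_L$-modules
\begin{equation}\label{eq_t}
 W_{n-1}\otimes\psi\twoheadrightarrow tW_n .
\end{equation}
By Lemma \ref{lem_control} and \eqref{eq_VJ}, $W_1$ is a direct sum of copies of $\psi$ and $\psib$. The graded piece $t^jW_n/t^{j+1}W_n$ is a quotient of $W_1\otimes\psi^j$, so it is a direct sum of copies of $\psi^{j+1}$ and $\psi^j\psib$.

\begin{defin}
Let $W$ be a representation of an open subgroup of $G_L$ whose composition factors have the form $\psi^a\psib^b$ with $a,b\geq 0$. We call such a factor \emph{\'etale} if $b=0$. We call $W$ \emph{separated} if it has a subrepresentation $U$ without \'etale factors such that all factors of $W/U$ are \'etale.
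\end{defin}

By \eqref{eq_inertia}, the \'etale factors are those which are unramified above $\pfb$. Subquotients of separated representations are separated, as one sees by taking intersections and images of $U$. We will see in Section \ref{sec_proof} that the obstructions to the separatedness of $W_n$ are extensions of the following kind.

\begin{defin}
An \emph{obstruction of degree $n$} is a $G_L$-subquotient $X$ of $W_n$ together with an exact sequence
\[
 0\to X'\to X\to X''\to 0
\]
such that $G_L$ acts on $X'$ by the character $\psi^n$ and on $X''$ by the character $\psib$.
\end{defin}

The class of an obstruction of degree $n$ lies in a finite direct sum of copies of $H^1(L,\chi_n)$, where
\[
 \chi_n:=\psi^n\psib^{-1}.
\]
Since the coefficients are $\Qp$-vector spaces, an extension splits as soon as it splits over an open subgroup. We will use this both globally and locally.

\section{Selmer groups of critical Hecke characters}
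Let us write $H^1_f$ for the Selmer groups of Bloch and Kato \cite{BK}. For a newform $F$ of weight $k\geq 2$, let $V(F)$ be an associated $p$-adic representation of $G_\QQ$, normalized to have Hodge--Tate weights $0$ and $1-k$. We need the following theorem of Kato. We use it only for forms with complex multiplication, where it rests on Rubin's work on elliptic units \cite{Rub}, cf.\ \cite[\S 15]{Kat}.

\begin{thm}[{\cite[Theorem 14.2]{Kat}}]\label{thm_kato}
If $1\leq r\leq k-1$ and $r\neq k/2$, then $H^1_f(\QQ,V(F)(r))=0$.
\end{thm}

\begin{cor}\label{cor_selmer}
For $n\geq 3$ we have $H^1_f(L,\chi_n)=0$.
\end{cor}
\begin{proof}
By \eqref{eq_abelian}, $\chi_n$ is a character of an open subgroup of the abelian group $\Gal(\Kab/K)$. After enlarging the coefficients, $\Ind_L^K\chi_n$ is therefore a direct sum of characters $\chi$ of $G_K$ extending $\chi_n$. By Shapiro's lemma it suffices to show that $H^1_f(\QQ,\Ind_K^\QQ\chi)=0$ for each of them.

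By \eqref{eq_inertia}, the character $\chi\eps^{-n}$ has Hodge--Tate weight $0$ at $\pf$ and $-(n+1)$ at $\pfb$. It thus comes from an algebraic Hecke character of $K$ whose theta series $F$ is a newform of weight $k=n+2$, and $\Ind_K^\QQ\chi\cong V(F)(n)$. We have $1\leq n\leq k-1$, and $n\neq k/2$ because $n\neq 2$. Now apply Theorem \ref{thm_kato}.
\end{proof}

\begin{prop}\label{prop_high}
Assume that $C$ has potentially good reduction at all non-split places. Then every obstruction $X$ of degree $n\geq 3$ splits.
\end{prop}
\begin{proof}
By Proposition \ref{prop_local}\ref{loc_b}, $X$ is unramified at almost all places. By Corollary \ref{cor_selmer} it suffices to check that its class satisfies the local condition of Bloch and Kato at each finite place $v$.

Let $v\mid\pf$. Then $\chi_n$ has Hodge--Tate weight $n\geq 3$ at $v$, so $H^0(L_v,\chi_n)$ and $H^2(L_v,\chi_n)$ vanish. By the local Euler characteristic formula and \cite[Corollary 3.8.4]{BK}, both $H^1(L_v,\chi_n)$ and $H^1_f(L_v,\chi_n)$ have dimension $[L_v:\Qp]$. Hence there is no condition at $v$.

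Let $v\mid\pfb$. The subspace $X^+:=\sum_{\tau\in I_v}(\tau-1)X$ is stable under $G_v$, and by \eqref{eq_ordinary} the group $I_v$ acts on it by $\eps$. Since $I_v$ acts trivially on $X'$ and by $\eps\neq 1$ on $X''$, the space $X^+$ meets $X'$ trivially and surjects onto $X''$. Thus $X$ splits over $G_v$.

Finally, let $v\nmid p$. Let us pass to a finite extension of $L_v$ over which $E$ has good reduction, and let $q$ be the cardinality of its residue field. The values $\alpha$ and $\bar\alpha$ of $\psi$ and $\psib$ on Frobenius satisfy $\alpha\bar\alpha=q$ and have complex absolute value $q^{1/2}$. The value $\alpha^n/\bar\alpha$ of $\chi_n$ therefore has absolute value $q^{(n-1)/2}$, and in particular it is different from $1$. By local duality and the Euler characteristic formula, the local $H^1$ vanishes unless $\alpha^n/\bar\alpha=q$.

In the remaining case we must have $n=3$ and $\alpha^2=\bar\alpha^2$. Then $E$ is supersingular at $v$, so $v$ is non-split by Deuring's criterion. By our assumption and Proposition \ref{prop_local}\ref{loc_b}, $X$ becomes unramified over a further finite extension. There Frobenius acts on $X'$ and $X''$ by scalars of different absolute value, so $X$ splits. In both cases the class of $X$ is locally trivial at $v$.
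\end{proof}

\section{The Ceresa class}
It remains to study the obstructions of degree two. For $b\in C(\Qbar)$ let $C_b\subseteq J$ be the image of $x\mapsto[x]-[b]$. The \emph{Ceresa cycle}
\[
 Z_b:=[C_b]-[-1]_*[C_b]
\]
is homologically trivial, and its class modulo algebraic equivalence does not depend on $b$. If $C$ is hyperelliptic and $b$ is a Weierstrass point, then $Z_b=0$.

Let us write $V:=V_pJ$, and let $L'/L$ be a finite extension over which $b$ is rational. The $p$-adic Abel--Jacobi map gives the \emph{Ceresa class}
\[
 \nu_b\in H^1\big(L',H^{2g-3}(J_{\Qbar},\Qp(g-1))\big)=H^1\big(L',(\textstyle\bigwedge^3V)(-1)\big).
\]
Let $\Pi$ be the geometric pro-$p$ fundamental group of $(C,b)$, and let $\uf$ be the $\Qp$-Lie algebra of $\Pi/[\Pi,[\Pi,\Pi]]$. It sits in an exact sequence of $G_{L'}$-modules
\begin{equation}\label{eq_u}
 0\to\uf_2\to\uf\to V\to 0,\qquad \uf_2=(\textstyle\bigwedge^2V)/\Qp(1).
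\end{equation}
We will use the following theorem of Hain and Matsumoto \cite{HM}: for $g\geq 3$, the class of \eqref{eq_u} is a rational multiple of the image of $\nu_b$ under the natural equivariant map $(\bigwedge^3V)(-1)\to\Hom(V,\uf_2)$.

\begin{prop}\label{prop_two}
Assume that the Ceresa cycle of $C$ has finite order modulo algebraic equivalence. Then every obstruction of degree two splits.
\end{prop}
\begin{proof}
Suppose first that $C$ is hyperelliptic. The involutions $(x,y)\mapsto(\iota x,-y)$ of the curves $C_n$ induce an involution of $W_2$ which commutes with $G_L$ and anticommutes with $t$. It acts by $-1$ on $W_1\subseteq V$, and hence by $+1$ on $tW_2$. Thus $W_2\cong W_1\oplus tW_2$ is semisimple, and the claim follows.

Now let $C$ be non-hyperelliptic, so that $g\geq 3$. Choose $b$ with $\varphi(b)=0$. By assumption, a non-zero multiple of $Z_b$ is rationally equivalent to the image of a divisor of degree zero on some curve $D$ under a correspondence. Let us enlarge $L'$ so that all these data are defined over it. By the functoriality of the Abel--Jacobi map, $\nu_b$ lies in the image of the map on cohomology induced by an equivariant map
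\[
 V_p\Jac(D)\to(\textstyle\bigwedge^3V)(-1).
\]
The target is a direct sum of characters. The source has Hodge--Tate weights in $\{0,1\}$, while $\chi_2$ has weight $2$ above $\pf$. Hence the $\chi_2$-isotypic component of $\nu_b$ vanishes. By the theorem of Hain and Matsumoto, the same holds for the class of \eqref{eq_u}.

Let us write $\uf_2=\uf_2'\oplus\uf_2''$, where $\uf_2'$ is the $\psi^2$-isotypic part and $\uf_2''$ has no \'etale factors. Let $V''\subseteq V$ be the $\psib$-isotypic part. The $\chi_2$-isotypic part of $\Hom(V,\uf_2)$ is $\Hom(V'',\uf_2')$. So we have shown that $V''$ lifts to a subrepresentation of $\uf/\uf_2''$. The preimage of this lift in $\uf$ shows that $\uf$ is separated.

The points $(b,0)\in C_n(L')$ form a compatible system of base points. Therefore the identification $M=H^{\mathrm{ab}}$ from the proof of Lemma \ref{lem_control} is $G_{L'}$-equivariant. As $\Pi/H$ is procyclic, we have $[\Pi,\Pi]=[\Pi,H]$. The images of $[\Pi,\Pi]$ and $[\Pi,[\Pi,\Pi]]$ in $M$ are thus $TM$ and $T^2M$. Consequently $W_2$ is a subquotient of $\uf$, and every obstruction of degree two is separated as a representation of $G_{L'}$. This means that it splits over $L'$, and hence over $L$.
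\end{proof}

\section{Bad reduction and the Ceresa cycle}
We can now state the main result.

\begin{thm}\label{thm_main}
Let $C$ be an admissible curve of type $K$. Then at least one of the following holds:
\begin{enumerate}
\item The stable reduction of $C$ is singular at some non-split place.
\item The Ceresa cycle of $C$ has infinite order modulo algebraic equivalence.
\end{enumerate}
\end{thm}

The proof is given in Section \ref{sec_proof}. Let us first draw some consequences.

\begin{cor}\label{cor_hyp}
Every hyperelliptic curve of type $K$ has singular stable reduction at some non-split place.
\end{cor}
\begin{proof}
Such a curve is admissible by Lemma \ref{lem_admissible}, and its Ceresa cycle is algebraically trivial.
\end{proof}

\begin{cor}
Let $A$ be a principally polarized abelian surface over $\Qbar$ which is isogenous to the square of a CM elliptic curve.
\begin{enumerate}
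\item At some place, the reduction of $A$ is a product of two supersingular elliptic curves with the product polarization.
\item If $A$ is the Jacobian of a curve, then at least one of the absolute Igusa invariants $J_{2i}^5/J_{10}^i$, $1\leq i\leq 4$, of this curve is not an algebraic integer.
\end{enumerate}
\end{cor}
\begin{proof}
If $A$ is itself a polarized product, any non-split place will do in (a). Otherwise $A$ is the Jacobian of a curve of genus two, and we take the place given by Corollary \ref{cor_hyp}. The stable reduction there is singular and of compact type, so it consists of two elliptic curves meeting in a point. They are supersingular because the place is non-split. Part (b) follows from Igusa's criterion: a curve of genus two has potentially good reduction at a place if and only if these invariants are integral there \cite[Th\'eor\`eme 1]{Liu}.
\end{proof}

\begin{rem}
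Neither alternative in Theorem \ref{thm_main} can be omitted. For the first one this is shown by hyperelliptic curves such as $y^2=x^6-1$. For the second one, consider the Klein quartic. It has potentially good reduction everywhere, and over $\QQ(\mu_7)$ its Jacobian is isogenous to the cube of an elliptic curve over $\QQ$ with CM by $\QQ(\sqrt{-7})$, cf.\ \cite{Elk}. It is therefore admissible. The theorem recovers the known fact that its Ceresa cycle has infinite order modulo algebraic equivalence, cf.\ \cite{Kmr}, without any computation of an Abel--Jacobi invariant.
\end{rem}

\section{Proof of the Theorem}\label{sec_proof}
\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose that both alternatives fail. By Propositions \ref{prop_high} and \ref{prop_two}, all obstructions of degree $n\geq 2$ split. Let us show by induction that every $W_n$ is separated as a representation of $G_L$. This is clear for $n=1$.

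Let $n\geq 2$, let $U_{n-1}\subseteq W_{n-1}$ be a subrepresentation as in the definition of separatedness, and let $U'\subseteq W_n$ be its preimage. Then $W_n/U'$ has only \'etale factors. The kernel $t^{n-1}W_n$ of $W_n\to W_{n-1}$ is a direct sum of copies of $\psi^n$ and $\psi^{n-1}\psib$. Let $X'$ be its $\psi^n$-isotypic part. Then $U'/X'$ has no \'etale factors.

The subspace $tU'$ is the image of $U_{n-1}\otimes\psi$ under \eqref{eq_t}. It is therefore a subrepresentation without \'etale factors, and $tW_n/tU'$ has only \'etale factors. The first property implies that $tU'\subseteq U'$ and $tU'\cap X'=0$. Thus $X'$ injects into
\[
 X:=U'/tU' .
\]
The kernel of the natural map $X/X'\to W_n/tW_n=W_1$ is a subquotient both of $U'/X'$ and of $tW_n/tU'$, so it is zero. Hence $X/X'$ is a subrepresentation of $W_1$ without \'etale factors, and $G_L$ acts on it by $\psib$. In other words, $X$ is an obstruction of degree $n$. Let $U_n\subseteq U'$ be the preimage of a $G_L$-stable complement of $X'$ in $X$. Then $U_n$ has no \'etale factors, and $W_n/U_n$ is an extension of $W_n/U'$ by $X'$. This completes the induction.

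Now let $v$ be any place of $\Qbar$ above $\pfb$. By \eqref{eq_ordinary}, $I_v$ acts by $\eps$ on $\sum_{\tau\in I_v}(\tau-1)(W_n/U_n)$. Since all factors of $W_n/U_n$ are unramified at $v$, this subspace is zero. Thus $W_n/U_n$ is unramified at $v$. On the other hand, $I_v$ acts by $\eps$ on all factors of $U_n$, so $U_n$ maps to zero in the coinvariants of $W_n$. We obtain
\[
 W_n/U_n=(W_n)_{I_v}=(M_{I_v}/T^nM_{I_v})\otimes\Qp .
\]
By Proposition \ref{prop_local}\ref{loc_a} this space has dimension at least $n(g-1)$. Since it is unramified at every place above $\pfb$, it is a quotient of $(N/T^nN)\otimes\Qp$. Hence
\[
 \dim_{\Qp}(N/T^nN)\otimes\Qp\geq n(g-1)\qquad\text{for all }n\geq 1 .
\]
As $g\geq 2$, the finitely generated $\Lambda$-module $N$ is not a torsion module. This contradicts Theorem \ref{thm_torsion}.
\end{proof}

\appendix
\section{The \texorpdfstring{$p$}{p}-rank of the Prym variety}\label{app}
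Here we prove Proposition \ref{prop_local}\ref{loc_c}. The stable reduction of \'etale $p$-covers of curves with good reduction has been studied by Raynaud \cite{Ray}, and the use of purity below follows his ideas.

Let $v\mid\pf$. Choose a finite extension $F$ of the completed maximal unramified extension of $L_v$ over which $C_1$ has a stable model $\Ycal$ and the points of $G:=E[\pf]$ are rational. Its residue field $k$ is algebraically closed. The group $G$ has order $p$ and acts on $\Ycal$. Let $\Ccal$ and $\Ecal$ be the smooth models of $C$ and $E$ over $\Ocal_F$.

\begin{lem}\label{lem_prank}
We have $\dim_{\Fp}H^1(\Ycal_k,\Fp)\leq g$.
\end{lem}
\begin{proof}
Let $w$ be the valuation of the function field $F(C)$ given by the special fiber $\Ccal_k$. The reduction of $\varphi\colon\Ccal\to\Ecal$ has degree prime to $p$, so it is separable. The reduction of $\pi\colon\Ecal\to\Ecal$ is purely inseparable of degree $p$. Hence the fiber of $\Ccal\times_{\Ecal,\pi}\Ecal$ over the generic point of $\Ccal_k$ is the spectrum of a purely inseparable field extension of degree $p$. It follows that $w$ has a unique extension $w_1$ to $F(C_1)$, and that its residue field is $k(\Ccal_k)^{1/p}$. This is a function field of genus $g$ on which $G$ acts trivially.

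A divisorial valuation above the closed point which does not come from a component of the stable model has a rational residue field. Indeed, it is obtained by resolving nodes and blowing up closed points. So $w_1$ comes from a component $Z$ of $\Ycal_k$, which is stable under $G$. Let $\tilde Z$ be its normalization. It suffices to show that
\[
 H^1(\Ycal_k,\Fp)\to H^1(\tilde Z,\Fp)
\]
is injective, since the target has dimension at most $g$.

Suppose that the kernel is non-zero. Since $G$ is a $p$-group, the kernel contains a non-zero $G$-invariant class. By proper base change this class defines a connected \'etale cyclic cover $\Ycal'\to\Ycal$ of degree $p$ in which $w_1$ splits completely. The scheme $\Ycal'$ is normal, hence integral; let $F'$ be its function field. By invariance every element of $G$ lifts to $\Ycal'$. Thus $F'/F(C)$ is Galois of degree $p^2$, and in particular abelian. The valuation $w$ has exactly $p$ extensions to $F'$. Its decomposition field $F''$ therefore has degree $p$ over $F(C)$, and $w$ splits completely in $F''$.

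The normalization $\Ccal''$ of $\Ccal$ in $F''$ is \'etale over the generic fiber and over the generic point of $\Ccal_k$. By Zariski--Nagata purity it is \'etale over $\Ccal$. Its special fiber is split over the generic point of the smooth curve $\Ccal_k$, so it is a trivial cover. Since $\Ccal$ is proper over a henselian ring, $\Ccal''\to\Ccal$ is then trivial as well. This is impossible, because $F''$ is a field.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}\ref{loc_c}]
For an abelian variety $A$ over $F$ with semistable reduction, let $s(A)$ be the sum of the toric rank of the reduction and the $p$-rank of its abelian part. This number is invariant under isogenies and additive in products. The normalization sequence of $\Ycal_k$ shows that
\[
 s(J_1)=\dim_{\Fp}H^1(\Ycal_k,\Fp),
\]
since both sides equal the first Betti number of the dual graph plus the sum of the $p$-ranks of the normalized components. Now $J_1$ is isogenous to $J\times B$, and $s(J)=g$ because $J$ has good ordinary reduction. Lemma \ref{lem_prank} gives $s(B)=0$. Thus $B$ has good reduction over $F$, of $p$-rank zero.
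\end{proof}

\begin{thebibliography}{BMM90}

\bibitem[BHK20]{BHK}
Y.~Bilu, P.~Habegger, and L.~K\"uhne, \emph{No singular modulus is a unit}, Int. Math. Res. Not. IMRN (2020), no.~24, 10005--10041.

\bibitem[BK90]{BK}
S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift, Vol.~I, Progr. Math., vol.~86, Birkh\"auser, 1990, pp.~333--400.

\bibitem[Blo84]{Blo}
S.~Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. \textbf{350} (1984), 94--108.

\bibitem[BMM90]{BMM}
J.-B. Bost, J.-F. Mestre, and L.~Moret-Bailly, \emph{Sur le calcul explicite des ``classes de Chern'' des surfaces arithm\'etiques de genre $2$}, Ast\'erisque \textbf{183} (1990), 69--105.

\bibitem[CK10]{CK}
J.~Coates and M.~Kim, \emph{Selmer varieties for curves with CM Jacobians}, Kyoto J. Math. \textbf{50} (2010), 827--852.

\bibitem[Eke87]{Eke}
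T.~Ekedahl, \emph{On supersingular curves and abelian varieties}, Math. Scand. \textbf{60} (1987), 151--178.

\bibitem[Elk99]{Elk}
N.~D. Elkies, \emph{The Klein quartic in number theory}, The eightfold way, MSRI Publ., vol.~35, Cambridge Univ. Press, 1999, pp.~51--101.

\bibitem[Fal83]{Fal}
G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[GL07]{GL}
E.~Z. Goren and K.~E. Lauter, \emph{Class invariants for quartic CM fields}, Ann. Inst. Fourier \textbf{57} (2007), 457--480.

\bibitem[HM05]{HM}
R.~Hain and M.~Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu \textbf{4} (2005), 363--403.

\bibitem[HP17]{HP}
P.~Habegger and F.~Pazuki, \emph{Bad reduction of genus $2$ curves with CM jacobian varieties}, Compos. Math. \textbf{153} (2017), 2534--2576.

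\bibitem[Iha86]{Iha}
Y.~Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. (2) \textbf{123} (1986), 43--106.

\bibitem[Kat04]{Kat}
K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kim10]{Kim}
M.~Kim, \emph{$p$-adic $L$-functions and Selmer varieties associated to elliptic curves with complex multiplication}, Ann. of Math. (2) \textbf{172} (2010), 751--759.

\bibitem[Kmr00]{Kmr}
K.~Kimura, \emph{On modified diagonal cycles in the triple products of Fermat quotients}, Math. Z. \textbf{235} (2000), 727--746.

\bibitem[Lan75]{Lan}
H.~Lange, \emph{Produkte elliptischer Kurven}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1975), 95--108.

\bibitem[Li21]{Li}
Y.~Li, \emph{Singular units and isogenies between CM elliptic curves}, Compos. Math. \textbf{157} (2021), 1022--1035.

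\bibitem[Liu93]{Liu}
Q.~Liu, \emph{Courbes stables de genre $2$ et leur sch\'ema de modules}, Math. Ann. \textbf{295} (1993), 201--222.

\bibitem[LRV24]{LRV}
E.~Lorenzo Garc\'ia, C.~Ritzenthaler, and F.~Rodriguez Villegas, \emph{An arithmetic intersection for squares of elliptic curves with complex multiplication}, preprint, 2024.

\bibitem[Ray90]{Ray}
M.~Raynaud, \emph{$p$-groupes et r\'eduction semi-stable des courbes}, The Grothendieck Festschrift, Vol.~III, Progr. Math., vol.~88, Birkh\"auser, 1990, pp.~179--197.

\bibitem[Rub91]{Rub}
K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991), 25--68.

\bibitem[Ser01]{Ser}
J.-P. Serre, appendix to K.~Lauter, \emph{Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields}, J. Algebraic Geom. \textbf{10} (2001), 19--36.

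\bibitem[ST68]{ST}
J.-P. Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem[Tat67]{Tat}
J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, pp.~158--183.

\end{thebibliography}
\end{document}
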